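\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Closed self-shrinking Platonic solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed embedded self-shrinkers in $\R^3$ of genus $5$, $7$, $11$, $19$ and $29$ with octahedral or icosahedral symmetry. The earlier constructions of Platonic self-shrinkers could not exclude ends; we exclude them by a lower bound for Gaussian area.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Singularities of the mean curvature flow in $\R^3$ are modeled on \emph{self-shrinkers}, the surfaces satisfying $H=\frac12\langle x,\nu\rangle$. These are the critical points of the Gaussian area
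\[
F(\Sigma)=\frac1{4\pi}\int_\Sigma e^{-|x|^2/4}.
\]

Few closed embedded examples are known. In genus zero there is only the round sphere, by Brendle \cite{B}. In genus one there are the tori of Angenent \cite{A} and Palasek \cite{P}. The gluing constructions of M{\o}ller \cite{M} and Kapouleas--McGrath \cite{KM} give closed examples, but only when the genus is sufficiently large.

In 1994 Chopp \cite{C} found numerically closed self-shrinkers resembling a hollow cube and a hollow octahedron with a hole through each face. Using min-max theory, Ketover \cite{K} proved that there are embedded self-shrinkers of genus $3$, $5$, $7$, $11$ and $19$ with the rotational symmetries of the Platonic solids. Hoffman--Mart\'in--White \cite{HMW} later produced such surfaces as blow-ups of mean curvature flows. Neither method shows that any of these surfaces is compact. The question is raised in \cite{K} and is recorded as open in \cite{BNS,HMW,P}. We prove:

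\begin{theorem}\label{main}
There are closed embedded self-shrinkers in $\R^3$ of genus $5$ and $7$ that are invariant under the full octahedral group, and of genus $11$, $19$ and $29$ that are invariant under the full icosahedral group.
\end{theorem}

The first four surfaces correspond to the cube, octahedron, dodecahedron and icosahedron. The fifth has one hole for each edge of the icosahedron. To our knowledge, no closed embedded self-shrinker was previously known to exist in any explicitly given genus greater than one.

Throughout the paper $G\subset O(3)$ is the octahedral or icosahedral reflection group, of order $48$ or $120$. We denote by $Q$ the $G$-orbit of a closed ray from the origin along a rotation axis, and by $N$ the number of rays in $Q$. We take $N\in\{6,8\}$ in the octahedral case and $N\in\{12,20,30\}$ in the icosahedral case. A \emph{$Q$-surface} is a closed, connected, $G$-invariant surface of genus $N-1$ smoothly embedded in $\R^3\setminus Q$. A \emph{$Q$-shrinker} is a properly embedded self-shrinker which is a limit of $Q$-surfaces, smoothly and with multiplicity one on compact sets. The main new ingredient is the following.

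\begin{theorem}\label{compact}
Let $\Sigma$ be a non-compact $Q$-shrinker. Then $F(\Sigma)\geq2.81$ in the octahedral case, and $F(\Sigma)>3$ in the icosahedral case.
\end{theorem}

Here is the idea in genus $7$. We slice $\Sigma$ by spheres about the origin. Far out, the ends are separated from one another. There are at least six of them, and by a maximum principle none is thinner than the shrinking cylinder. So the slices are long, and this costs Gaussian area. Closer to the origin the slices can become short only by turning into eight small curves around $Q$. In doing so they sweep out much of the sphere, which also costs area. A single monotone quantity records both costs.

To deduce Theorem \ref{main} we write down a family of $Q$-surfaces whose Gaussian area stays below these thresholds at every scale. This is a quantitative counterpart of the Catenoid Estimate of Ketover--Marques--Neves \cite{KMN}. We then apply the flow argument of \cite{HMW} to this family (see \cite{CS,IW} for related arguments). The numerical inequalities in the paper can be checked on a pocket calculator.

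We do not settle the tetrahedral case, of genus $3$. Nor do we show that our surfaces coincide with the min-max limits of \cite{K}.

Section 1 contains the analytic estimates, which use no symmetry. Theorem \ref{compact} is proved in Section 2 and Theorem \ref{main} in Section 3.

\section{Estimates for Gaussian area}

All self-shrinkers below are properly embedded. We use three known facts. Such a surface has quadratic area growth \cite{DX}. It is connected, by the Frankel property \cite{CM}. If it has genus zero, it is a plane through the origin, the sphere of radius $2$, or a cylinder of radius $\sqrt2$ \cite{B}.

Let $B_r$ be the closed ball of radius $r$ about the origin and $S_r=\partial B_r$. Call $r$ \emph{regular} if $S_r$ is transverse to the self-shrinker $\Sigma$. The operator $\LL=\Delta_\Sigma-\frac12\langle x,\nabla\,\cdot\,\rangle$ acts on the restriction of a function $f$ on $\R^3$ by $\LL f=\operatorname{tr}_{T\Sigma}D^2f-\frac12\langle x,Df\rangle$. Let $z$ be the coordinate along a line through the origin, $\rho$ the distance to that line, and $\nu_z$ the component of $\nu$ along it. Then
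\begin{equation}\label{quadrics}
\begin{gathered}
(\LL+1)(|x|^2-4)=0,\qquad (\LL+1)(\rho^2-2)=2\nu_z^2,\\
(\LL+1)(2z^2-\rho^2)=2-6\nu_z^2.
\end{gathered}
\end{equation}
The use of quadrics as barriers is classical (see \cite{E}). We need two instances.

\begin{lemma}\label{thick}
Let $r>2$ be regular and let $E$ be a component of $\Sigma\cap\{|x|\geq r\}$. If $\rho<\sqrt2$ on $\partial E$, then $E$ is compact.
\end{lemma}

\begin{proof}
Put $u=|x|^2-4>0$. Choose $\delta>0$ so that $f=\delta+(\rho^2-2)/u$ is negative on $\partial E$. The function $f$ is bounded on $E$, and $\operatorname{div}(u^2e^{-|x|^2/4}\nabla f)\geq0$ by \eqref{quadrics}. Testing with $\eta^2f_+$, for a cutoff function $\eta$, gives
\[
\int_E\eta^2|\nabla f_+|^2u^2e^{-|x|^2/4}\leq4\int_Ef_+^2|\nabla\eta|^2u^2e^{-|x|^2/4}.
\]
The right side tends to zero as the cutoff moves out to infinity. Hence $f_+=0$, and so $\delta(|x|^2-4)\leq2$ on $E$.
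\end{proof}

\begin{lemma}\label{finger}
Let $r>2$ be regular and let $D$ be a component of $\Sigma\cap B_r$. Then $D$ meets $B_2$, and $D$ is not contained in the cone $\{z>0,\ 2z^2>\rho^2\}$.
\end{lemma}

\begin{proof}
At a minimum of $|x|$ on $D$ we have $4-|x|^2=\LL|x|^2\geq0$. Suppose that $D$ lies in the cone, and let $t\geq0$ be the maximum of $(4-|x|^2)/(2z^2-\rho^2)$ on $D$. Then $f=|x|^2-4+t(2z^2-\rho^2)$ is non-negative on $D$ and vanishes at an interior point $p$.

If $t=0$, the strong maximum principle gives $D=S_2$, which is not in the cone. If $t>0$, the normal at $p$ is parallel to $Df$, whose $z$ and $\rho$ components are $2(1+2t)z$ and $2(1-t)\rho$. Since $1+2t>|1-t|$ and $2z^2>\rho^2$, we get $3\nu_z^2>1$. Then $\LL f(p)=t(2-6\nu_z^2)<0$, which is impossible at a minimum.
\end{proof}

We next derive a variant of the usual monotonicity formula. Assume that $\Sigma$ is non-compact and $0\notin\Sigma$. Let $\Sigma_+$ be an unbounded union of components of $\Sigma\cap\{|x|\geq r_0\}$, where $r_0>2$ is regular. It divides $\{|x|\geq r_0\}$ into two sides, not necessarily connected. Let $K$ be one of them. We use the variable
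\[
s=r^2/4,\qquad s_0=r_0^2/4.
\]
Let $v(s)$ be the fraction of the area of $S_r$ that lies in $K$. For regular $r$ put $\Gamma_r=\Sigma_+\cap S_r$ and $\omega=|\nabla^\Sigma|x||$, and define
\[
m(s)=\frac1{2\pi r}\int_{\Gamma_r}\omega,\qquad
\ell(s)=\frac1{2\pi r}\int_{\Gamma_r}1,\qquad
a(s)=\frac1{2\pi r}\int_{\Gamma_r}\frac1\omega.
\]
Finally, set
\[
\Lambda(s)=(1-e^{-s})m(s)+\int_s^\infty a(t)e^{-t}\,dt,\qquad
\kappa(s)=1-\frac{1-e^{-s}}s,
\]
and $g(s)=4s\kappa(s)$. Since $\kappa(s)=1-\int_0^1e^{-st}dt$, the function $\kappa$ is increasing and concave.

\begin{proposition}\label{mono}
The functions $\Lambda$ and $v$ extend to locally absolutely continuous functions on $[s_0,\infty)$. Moreover $\Lambda$ is non-increasing, $0\leq\Lambda\leq F(\Sigma)$, and almost everywhere
\begin{align}
-(\Lambda^2)'&\geq2\kappa\,(\ell^2-\Lambda^2),\label{ode1}\\
-\Lambda'&\geq g\,(1-\Lambda^2/\ell^2)_+^{1/2}\,|v'|.\label{ode2}
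\end{align}
\end{proposition}

\begin{proof}
By analyticity the set $\{\omega=0\}$ has area zero. So the coarea formula distributes the area of $\Sigma_+$ as $4\pi a\,ds$. Integrating $\LL|x|^2=4-|x|^2$ between two spheres gives $(se^{-s}m)'=(1-s)e^{-s}a$. With $d=a-m\geq0$, this yields
\begin{equation}\label{deriv}
m'=(1/s-1)\,d,\qquad \Lambda'=-\kappa d.
\end{equation}
The same computation applies to all of $\Sigma$, for all $s>0$. The resulting function dominates $\Lambda$, and equals $F(\Sigma)$ for small $s$. Thus $\Lambda\leq F(\Sigma)$.

By \eqref{deriv}, $m$ is bounded and $(e^{-s}m)'\geq-ae^{-s}$. Integrating to infinity gives $m\leq\Lambda$. Also $\ell^2\leq ma$ by Cauchy--Schwarz. Therefore $\Lambda d\geq\ell^2-\Lambda^2$, which is \eqref{ode1}.

The radial projection of $\Sigma$ to $S_1$ has Jacobian $\sqrt{1-\omega^2}/r^2$. Hence $v$ is locally absolutely continuous, and
\[
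4s|v'|\leq\frac1{2\pi r}\int_{\Gamma_r}\frac{\sqrt{1-\omega^2}}\omega\leq\sqrt{ad}.
\]
Since $d/a=1-m/a\geq1-m^2/\ell^2\geq1-\Lambda^2/\ell^2$, we obtain \eqref{ode2}.
\end{proof}

To integrate these inequalities we will have lower bounds for $\ell^2$ in terms of the functions
\begin{align*}
\Theta(s)&=\begin{cases}10.25&1\leq s\leq3/2,\\ 14.58/s+1.21/s^2&s>3/2,\end{cases}\\
J(v)&=\min\{24v-4v^2,\ 28-24v-4v^2,\ 20-12v-\tfrac94v^2\}.
\end{align*}
Put $v_*=0.665$. Note that $\Theta<10.26$, while the second and third entries of $J$ exceed $10.26$ on $[0,v_*]$.

\begin{proposition}\label{comparison}
Let $\sigma\geq1$. Let $\Lambda\geq0$ be non-increasing and locally absolutely continuous on $[\sigma,\infty)$. Suppose that \eqref{ode1} holds almost everywhere for some function $\ell\geq\sqrt\Theta$. Then $\Lambda(\sigma)\geq2.81$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma\leq1.04$;
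\item[(b)] there is a locally absolutely continuous $v:[\sigma,\infty)\to[0,v_*]$ with $v(\sigma)=v_*$ such that \eqref{ode2} and $\ell^2\geq J(v)$ hold almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the continuous decreasing function
\[
\phi(s)=\begin{cases}7.98-1.64(s-1)-1.2(s-1)^2&1\leq s\leq3/2,\\ 14.5775/(s+\frac58)&s\geq3/2.\end{cases}
\]
We claim that $-\phi'\leq2\kappa(\Theta-\phi)$. For $t=s-1\in[0,\frac12]$, concavity gives $2\kappa\geq0.735+0.456t$. Hence
\[
2\kappa(\Theta-\phi)\geq1.668+2.24t+1.62t^2\geq1.64+2.4t=-\phi'.
\]
For $y=1/s\in(0,\frac23)$, the inequality $e^{-s}\geq e^{-3/2}(\frac52-s)$ gives $2\kappa\geq1.553-0.885y$. Hence
\begin{align*}
\frac{2\kappa(\Theta-\phi)}{-\phi'}&\geq2\kappa\Big(\tfrac58(1+\tfrac58y)+0.083(1+\tfrac58y)^2\Big)\\
&\geq(1.553-0.885y)(0.708+0.494y+0.032y^2).
\end{align*}
This cubic is concave on $[0,\frac23]$ and exceeds $1$ at both endpoints, which proves the claim.

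By \eqref{ode1} we now have $(\Lambda^2-\phi)'\leq2\kappa(\Lambda^2-\phi)$. If $\Lambda^2-\phi$ were negative somewhere, it would tend to $-\infty$. Therefore
\begin{equation}\label{phi}
\Lambda^2\geq\phi\quad\text{on }[\sigma,\infty).
\end{equation}
Since $\phi(1.04)>2.81^2$, this proves (a).

For (b), let $\Psi$ be the piecewise linear function on $[0,v_*]$ whose graph joins $(v_0,\Lambda_0)=(0,0)$ and the points $(v_i,\Lambda_i)$ of Table \ref{table}. Put $c_0=1$. For $1\leq i\leq13$ the entries satisfy
\begin{gather*}
\Lambda_i^2\leq\phi(\sigma_i),\qquad g_i\leq g(\sigma_i),\qquad c_i^2\leq1-\Lambda_i^2/J(v_i),\\
\Lambda_i-\Lambda_{i-1}\leq g_i\min(c_{i-1},c_i)\,(v_i-v_{i-1}).
\end{gather*}

\begin{table}[ht]
\begin{tabular}{r|ccccc}
$i$&$v_i$&$\Lambda_i$&$\sigma_i$&$g_i$&$c_i$\\ \hline
1&0.140&1.50&5.85&19.4&0.560\\
2&0.191&1.80&3.87&11.5&0.519\\
3&0.238&2.00&3.01&8.23&0.520\\
4&0.284&2.15&2.52&6.40&0.536\\
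5&0.341&2.30&2.13&4.99&0.560\\
6&0.384&2.40&1.90&4.19&0.576\\
7&0.434&2.50&1.70&3.53&0.594\\
8&0.491&2.60&1.53&2.98&0.612\\
9&0.536&2.67&1.40&2.58&0.625\\
10&0.572&2.72&1.29&2.26&0.635\\
11&0.606&2.76&1.19&1.97&0.599\\
12&0.638&2.79&1.11&1.75&0.544\\
13&0.665&2.81&1.04&1.57&0.480
\end{tabular}
\medskip
\caption{The barrier $\Psi$.}\label{table}
\end{table}

Since $J$ is concave, $\Psi^2/J$ is convex on each interval $[v_{i-1},v_i]$. It tends to $0$ at $v=0$. Thus $1-\Psi^2/J\geq\min(c_{i-1},c_i)^2$ on the $i$th interval.

Let $Z=\Lambda-\Psi(v)$. Suppose that $Z(s)<0$ and $v(s)\in[v_{i-1},v_i]$. Then $\Lambda(s)<\Lambda_i$, so $s>\sigma_i$ by \eqref{phi}, and $g(s)\geq g_i$. At almost every such $s$, \eqref{ode2} gives
\[
-\Lambda'\geq g_i\min(c_{i-1},c_i)|v'|\geq|(\Psi\circ v)'|.
\]
Hence $Z'\leq0$ almost everywhere on $\{Z<0\}$. If $Z=-\delta<0$ at some point, then from that point on $Z\leq-\delta$, and so $\ell\geq\Psi(v)\geq\Lambda+\delta$. Then \eqref{ode1} gives $(\Lambda^2)'\leq-2\kappa(1)\delta^2$ on a half-line, which is absurd. Thus $Z\geq0$, and $\Lambda(\sigma)\geq\Psi(v_*)=2.81$.
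\end{proof}

\section{Proof of Theorem \ref{compact}}

Let $\Delta$ be a closed fundamental chamber of $G$. It is a cone with three edges $e_1,e_2,e_3$, labeled so that $Q=G\cdot e_1$. Let $\pi/q_i$ be the dihedral angle at $e_i$, and let $W_i$ be the closed wall opposite $e_i$. Then
\[
N=\frac{|G|}{2q_1},\qquad \frac1{q_1}+\frac1{q_2}+\frac1{q_3}=1+\frac4{|G|}.
\]
The images of $\Delta\setminus W_i$ under the stabilizer of $e_i$ form an open convex cone $U_i$. The cones $U_2$ and $U_3$ are disjoint from $Q$. Any two edges of $\Delta$ make an angle of at most $\arccos(1/\sqrt3)$, so each $U_i$ lies in a cone of the kind appearing in Lemma \ref{finger}.

If $X\subset\Delta$ is connected, the component of $G\cdot X$ containing $X$ is the orbit of $X$ under the group generated by the reflections in the walls that $X$ meets. In particular this component lies in $U_i$ if $X$ misses $W_i$, and it is $G$-invariant if $X$ meets all three walls.

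A $G$-invariant embedded surface misses the origin, since $G$ preserves no plane. If it is closed or is a self-shrinker, it contains no open piece of a mirror plane, and so it meets the walls and edges orthogonally. It follows that a $Q$-shrinker is disjoint from $Q$. By Brendle's theorem it therefore has positive genus.

The following lemma is a variant of \cite[Theorem 17]{HMW}.

\begin{lemma}\label{quad}
Let $M$ be a closed connected $G$-invariant surface embedded in $\R^3\setminus Q$. Then $M$ has genus at least $N-1$. If equality holds, then $P=M\cap\Delta$ is a disk with four sides, lying in cyclic order on $W_1,W_2,W_1,W_3$, and each $M\cap U_i$ has genus zero.
\end{lemma}

\begin{proof}
The surface $P\cong M/G$ is connected and meets every wall. Let $n_i$ be the number of its corners on $e_i$. Since $n_1=0$, both $n_2$ and $n_3$ are even, and
\[
\frac{\chi(M)}{|G|}=\chi(P)-\frac{n_2}2\Big(1-\frac1{q_2}\Big)-\frac{n_3}2\Big(1-\frac1{q_3}\Big).
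\]
If $\partial P$ is connected, then $n_2,n_3\geq2$. If $\partial P$ has two components, then $\chi(P)\leq0$ and some $n_i\geq2$. Otherwise $\chi(P)\leq-1$. In all cases $\chi(M)\leq|G|(1/q_2+1/q_3-1)=4-2N$. Equality holds only for a disk with $n_2=n_3=2$, and this forces the stated order of the sides. Gluing $2q_i$ copies of $P\setminus W_i$, we see that $M\cap U_1$ is an annulus and that $M\cap U_i$ is a sphere with $q_i$ holes for $i=2,3$.
\end{proof}

For the rest of the section $\Sigma$ is a non-compact $Q$-shrinker. For regular $r>2$, call the components of $\Sigma\cap\Delta\cap B_r$ \emph{inner} and those of $\Sigma\cap\Delta\cap\{|x|\geq r\}$ \emph{outer}. By Lemma \ref{finger},
\begin{equation}\label{inner}
\text{every inner component meets $B_2$ and all three walls.}
\end{equation}
The slice $\Sigma\cap\Delta\cap S_r$ consists of loops and arcs that miss the edges. Call an arc \emph{essential} if it joins $W_2$ to $W_3$.

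By writing a nearby $Q$-surface as a normal graph, we may identify an arbitrarily large compact part of $\Sigma\cap\Delta$ with a subset of the quadrilateral $P$, respecting the walls. We always take this part so large that, for each outer component under discussion, the slice curves we consider and a point on each wall it meets can be joined within that part of the component. An essential arc divides $P$ into two \emph{halves}, each containing one of the two sides on $W_1$. The $G$-orbit of a half is a sphere with $N$ holes.

\begin{lemma}\label{outer}
Let $E$ be an outer component at the regular radius $r>2$. If $E$ meets all three walls, then $E\cap S_r$ is a single essential arc. Otherwise each curve of $E\cap S_r$ meets the same walls as $E$, and if $E$ is also unbounded then
\begin{equation}\label{tube}
\frac{\operatorname{length}(G\cdot(E\cap S_r))}{2\pi r}\geq T_q(s):=\frac{|G|}{2\pi}\arcsin\frac{\sin(\pi/q)}{\sqrt{2s}}.
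\end{equation}
Here $q=q_i$ if $E$ meets the two walls containing $e_i$, and $q=2$ if $E$ meets at most one wall.
\end{lemma}

\begin{proof}
The slice cuts $P$ into pieces, and every slice curve borders an inner component. By \eqref{inner}, no arc joins the two sides on $W_1$. So each inessential curve $\gamma$ cuts off a disk in $P$ that meets only the walls met by $\gamma$. By \eqref{inner} again, this disk contains no inner component, and hence no other slice curve. Consequently a piece that is not an inner component is such a disk, or a strip between two essential arcs, or a half. This proves everything except \eqref{tube}.

Suppose that $E$ is unbounded and misses a wall. Let $\widetilde E$ be the component of $G\cdot E$ containing $E$. If $E$ meets the two walls containing $e_i$, each boundary curve of $\widetilde E$ is invariant under the rotation of order $q=q_i$ about $e_i$. By Lemma \ref{thick}, one of these curves contains a point at distance at least $\sqrt2$ from the axis. That curve passes through all $q$ rotates of the point, so its length is at least $2qr\arcsin(\sqrt2\sin(\pi/q)/r)$. There are $|G|/2q$ disjoint copies of $\widetilde E$, and \eqref{tube} follows.

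If $E$ meets at most one wall, then $\partial\widetilde E$ is a single closed curve, and it has at least $|G|/2$ copies. Lemma \ref{thick}, applied to a line through one of its points, shows that its length is at least $2r\arcsin(\sqrt2/r)$. This gives \eqref{tube} with $q=2$.
\end{proof}

The function $T_q$ decreases with $q$. Since $(\arcsin y)^2\geq y^2+y^4/3$,
\begin{equation}\label{T}
\begin{aligned}
&T_4(s)^2=T_3(\tfrac32s)^2\geq\Theta(s)&&\text{if }|G|=48,\\
&T_5(s)^2\geq62/s\geq1.07^2\,\Theta(s)&&\text{if }|G|=120.
\end{aligned}
\end{equation}

Fix a regular $r_0$ with $1<s_0<1.04$, and an unbounded outer component $E_0$ at radius $r_0$. We apply Proposition \ref{mono} to $\Sigma_+=G\cdot E_0$. Each reflection in $G$ preserves the two sides of $\Sigma_+$, so all the rays of $Q$ lie on the same side. Let $K$ be the other side.

Suppose first that $E_0$ misses a wall. For each regular $r>r_0$ it contains an unbounded outer component that misses a wall. By Lemma \ref{outer}, $\ell\geq T_4$ in the octahedral case and $\ell\geq T_5$ in the icosahedral case. By \eqref{T}, Proposition \ref{comparison}(a) applies to $(\Lambda,\ell)$ or to $(\Lambda,\ell)/1.07$, respectively. As $1.07\cdot2.81>3$, the theorem follows in this case.

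From now on assume that $E_0$ meets all three walls. Put $q=\max(q_2,q_3)$ and $n=|G|/2q$.

\begin{lemma}\label{states}
For each regular $r>r_0$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $\ell\geq T_q(s)$ and $\ell^2\geq4v(n-v)$;
\item[(ii)] $\ell^2\geq4(1-v)(N-1+v)$.
\end{enumerate}
Moreover, {\rm(i)} holds for all sufficiently large regular $r$.
\end{lemma}

\begin{proof}
Consider a $G$-invariant region of area $A$ in the unit sphere, each of whose components has at least $k$ images under $G$. Its components have areas $A_j\leq A/k$. By the spherical isoperimetric inequality, its perimeter is at least
\begin{equation}\label{iso}
\sum_jA_j\sqrt{4\pi/A_j-1}\geq\sqrt{A(4\pi k-A)}.
\end{equation}

Suppose that $E_0\cap S_r$ contains no essential arc. By Lemma \ref{outer}, an unbounded outer component at radius $r$ inside $E_0$ misses $W_2$ or $W_3$, and $\ell\geq T_q$. Each curve of $E_0\cap S_r$ cuts off from the triangle $\Delta\cap S_r$ a disk that misses $W_2$ or $W_3$. The complement of these disks is connected and contains the vertex on $Q$, so it is disjoint from $K$. Thus each component of $K\cap S_r$ has at least $n$ images, and \eqref{iso} gives (i).

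Suppose instead that $E_0\cap S_r$ contains an essential arc $\gamma$. By Lemma \ref{outer}, $\gamma_0=E_0\cap S_{r_0}$ is a single essential arc. The half $P_0$ that it bounds on the side of $E_0$ contains $E_0\cap S_r$, and contains no inner component at radius $r_0$. Let $P_1\subset P_0$ be the half cut off by $\gamma$. Every inner component at radius $r$ meets $B_2$, so none lies in $P_1$. Hence $P_1$ contains no slice curve at radius $r$ other than $\gamma$.

It follows that $\gamma$ is the only essential arc of $E_0\cap S_r$, since two such arcs would cut off nested halves. The remaining curves of $E_0\cap S_r$ lie between $\gamma_0$ and $\gamma$, so they miss $W_1$. A path along $W_2\cap S_r$ from $Q$ to $W_1$ therefore crosses $E_0$ an odd number of times, and $W_1\cap S_r\subset K$. Thus each component of $S_r\setminus K$ has at least $N$ images, and \eqref{iso} gives (ii).

In this second case $\Sigma\cap\Delta\cap B_r$ lies in the half complementary to $P_1$, so $\Sigma\cap B_r$ has genus zero. Since $\Sigma$ has positive genus, this cannot happen for large $r$.
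\end{proof}

We now normalize $(\Lambda,\ell,v)$ so that Proposition \ref{comparison} applies in all cases.

If $N=8$, then $(q,n)=(4,6)$ and we change nothing. Alternative (ii) reads $\ell^2\geq28-24v-4v^2$.

If $N=6$, then $(q,n)=(3,8)$. We replace the three functions by $\Lambda(\frac32s)$, $\ell(\frac32s)$ and $\frac43v(\frac32s)$, for $s\geq s_0$. Inequalities \eqref{ode1} and \eqref{ode2} persist, because $\Lambda'\leq0$, $\kappa(\frac32s)\geq\kappa(s)$ and $g(\frac32s)\geq\frac32g(s)$. The second bound in (i) becomes $\ell^2\geq24v-\frac94v^2$, and (ii) becomes $\ell^2\geq20-12v-\frac94v^2$.

In the icosahedral case $q\leq5$ and $n,N\geq12$. We divide all three functions by $1.07$, which preserves \eqref{ode1} and \eqref{ode2}. Then (i) gives $\ell^2\geq44v-4v^2$. Alternative (ii) gives $\ell^2\geq38.4-37.4v-4v^2$, which exceeds $28-24v-4v^2$ when $v\leq v_*$.

Put $\bar v=\min(v,v_*)$. Using \eqref{T}, we see in every case that
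\[
\ell^2\geq\Theta\quad\text{and}\quad\ell^2\geq J(\bar v)
\]
at each regular value, unless (i) fails and $v>v_*$. Let $\sigma$ be the supremum of these exceptional values of $s$, or $\sigma=s_0$ if there are none. It is finite by Lemma \ref{states}. If $\sigma=s_0$, we apply Proposition \ref{comparison}(a). Otherwise $\bar v(\sigma)=v_*$ by continuity, and we apply Proposition \ref{comparison}(b) with $\bar v$. Either way the normalized function satisfies $\Lambda(\sigma)\geq2.81$. By Proposition \ref{mono}, $F(\Sigma)\geq2.81$ in the octahedral case and $F(\Sigma)\geq1.07\cdot2.81>3$ in the icosahedral case.\qed

\section{Proof of Theorem \ref{main}}

A compact $Q$-shrinker is diffeomorphic to the $Q$-surfaces converging to it, so it has genus $N-1$. By Theorem \ref{compact} it therefore suffices to find a $Q$-shrinker with $F\leq F_0$, where $F_0=2.806$ in the octahedral case and $F_0=3$ in the icosahedral case.

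We first construct a path of $Q$-surfaces $M$ satisfying
\begin{equation}\label{scales}
F(cM)\leq F_0\quad\text{for all }c>0.
\end{equation}
Identify $\R^3\setminus\{0\}$ with $S_1\times\R$ by $(\theta,u)\mapsto e^u\theta$, and let $dA$ denote area in the product metric. With $f(x)=\exp(1+x-e^x)$ and $x=\log(c^2/4)$,
\begin{equation}\label{cyl}
F(cM)=\frac1{\pi e}\int_Mf(x+2u)\,dA.
\end{equation}
Our surfaces will be symmetric under $u\mapsto-u$, so the next lemma removes the dependence on $c$.

\begin{lemma}\label{weight}
For $x\in\R$ and $0\leq u\leq0.28$,
\[
\tfrac12\big(f(x+2u)+f(x-2u)\big)\leq\Omega(u):=1-2u^2+\tfrac{10}3u^4.
\]
\end{lemma}

\begin{proof}
Put $y=2u$, $\beta=\tanh y$, $\delta=y-\beta$ and $1+\epsilon=e^x\cosh y$. The left side equals $X/\cosh y$, where $X=(1+\epsilon)e^{-\epsilon}\cosh(\delta-\beta\epsilon)$. If $\epsilon\leq0$, then
\[
\log X\leq-\frac{\epsilon^2}2+\frac{(\delta-\beta\epsilon)^2}2\leq\frac{\delta^2}{2(1-\beta^2)}=\frac{(y\cosh y-\sinh y)^2}2.
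\]
If $\epsilon\geq0$, then $(1+\epsilon)\cosh\beta\epsilon\leq e^\epsilon$ by comparing power series, since $\beta^2<1/3$. So $X\leq\cosh\delta$, and the same final bound holds.

For $y\leq0.56$ we have $y\cosh y-\sinh y\leq0.35y^3$, and hence $X\leq1+0.062y^6$. The alternating Taylor series of $1/\cosh y$ gives $1/\cosh y\leq1-\frac12y^2+\frac5{24}y^4-0.07y^6$ in this range. The lemma follows.
\end{proof}

Consider first the octahedral case. On $S_1$ let $R$ be the Euclidean distance to $Q\cap S_1$. The set $\{R\leq0.605\}$ consists of $N$ disjoint caps, and a cap of Euclidean radius $R$ has area $\pi R^2$. For $0<b\leq0.27$ and $0<\mu\leq1$, let $\Gamma_{b,\mu}$ be the polygonal arc in the $(R,u)$-plane with vertices
\[
(b,0),\quad(b,\,0.06\mu),\quad(b+0.09,\,0.18\mu),\quad(b+0.33,\,0.28\mu).
\]
Revolve it about each ray of $Q$, add the part of the sphere $\{u=0.28\mu\}$ where $R\geq b+0.33$, and double the result across $\{u=0\}$. We obtain two spheres joined by $N$ necks, which we denote by $M_{b,\mu}$.

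Let $dl$ be arc length in the $(R,u)$-plane. The band generated by an element of the arc has area at most $2\pi R\,dl$. By \eqref{cyl} and Lemma \ref{weight}, $F(cM_{b,\mu})\leq\frac8eV_N(b,\mu)$ for all $c$, where
\[
V_N(b,\mu)=\frac N2\int_{\Gamma_{b,\mu}}\Omega(u)R\,dl+\Omega(0.28\mu)\Big(1-\frac N4(b+0.33)^2\Big).
\]
Our path has two stages. First $b$ increases to $0.27$ with $\mu=1$. Then $\mu$ decreases with $b=0.27$.

For $\mu=1$ the three segments have lengths $0.06$, $0.15$ and $0.26$. Integrating polynomials, we find
\[
\int\Omega\,dl<0.44005,\qquad\int\Omega\,(R-b)\,dl<0.05539,\qquad\Omega(0.28)<0.86369.
\]
Therefore
\begin{equation}\label{stage1}
V_8(b,1)\leq0.8972+0.6202\,b-1.727\,b^2<0.953.
\end{equation}

For the second stage write $V_8(0.27,\mu)=A(\mu)-D(\mu)$, where $A$ is the same expression with $\Omega$ replaced by $1$. The function $A$ is convex, with $A(0)=0.8542$ and $A(1)=1.033$. By the first inequality in \eqref{stage1}, $D(1)\geq0.094$. Also $D(\mu)\geq\mu^3D(1)$, because $1-\Omega(\mu u)\geq\mu^2(1-\Omega(u))$ and the vertical scaling multiplies $dl$ by at least $\mu$. Thus
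\[
V_8(0.27,\mu)\leq0.8542+0.1788\mu-0.094\mu^3<0.953.
\]

Next, $V_6=\frac34V_8+\frac14\Omega(0.28\mu)$. So $V_6(b,1)<0.953$, and
\[
V_6(0.27,\mu)\leq0.8907+0.1341\mu-0.1045\mu^3<0.953.
\]
Since $0.953\cdot8/e<2.805$, the bound \eqref{scales} holds with room to spare along both stages.

In the icosahedral case we make the same construction after shrinking the $(R,u)$-plane by a small fixed factor $\epsilon$. Since $\Omega\leq1$, all dilates then have Gaussian area at most $\frac8e(1+O(\epsilon^2))<3$.

In either case we round off the corners of the profile curve slightly, before translating it by $b$ and scaling it by $\mu$. This gives a continuous path of smooth $Q$-surfaces satisfying \eqref{scales}.

The rest of the proof follows the method of Hoffman--Mart\'in--White. Given a closed embedded surface $M$, let $w(x,t)$ solve the level set equation \cite{ES} with initial value the truncated signed distance to $M$, negative inside. Write $M(t)=\{w(\cdot,t)=0\}$. We need the following facts, which are collected in \cite[Sections 2 and 3]{HMW}. They rest on work of Bamler--Kleiner \cite{BK}, Choi--Haslhofer--Hershkovits \cite{CHH} and White \cite{W}. The area bound is Huisken's monotonicity formula \cite{H}.

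\begin{theorem}\label{flow}
There is a time $T_{\rm pos}\in(0,\infty]$ with the following properties.
\begin{enumerate}
\item Almost every $t<T_{\rm pos}$ is a regular time. At such a time $M(t)$ is a smooth closed embedded surface, its total genus is at most that of $M$, and $w$ changes sign across it.
\item Let $0<t\leq T_{\rm pos}$ and $p\in M(t)$. Then for some regular times $t_j\uparrow t$, the surfaces $(M(t_j)-p)/\sqrt{t-t_j}$ converge on compact sets, smoothly and with multiplicity one, to a self-shrinker $\Sigma$. It satisfies $F(\Sigma)\leq F((M-p)/\sqrt t)$.
\item If $T_{\rm pos}<\infty$, some such $\Sigma$ at time $T_{\rm pos}$ has positive genus.
\end{enumerate}
\end{theorem}

Say that a $Q$-surface \emph{closes} if $w\leq0$ somewhere on $Q\times[0,\infty)$. Along our path, $w$ varies continuously in the supremum norm, and the sets $\{w\leq0\}$ are uniformly bounded in space-time. So closing is a closed condition.

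Suppose that $\{w(\cdot,t)<0\}$ contains, for some $t$, a dilate of Angenent's torus \cite{A} centered at a point of $Q$. The torus shrinks to its center. By the comparison principle the surface closes, and so do all nearby surfaces of the path. This applies at $t=0$ to $M_{b,1}$ with $b$ small, since a small torus then fits around a neck.

On the other hand, the surfaces of the second stage do not close when $\mu$ is small. Indeed, they stay a fixed distance from $Q$, so there is a $t_0>0$ such that none of their flows meets $Q$ by time $t_0$. As $\mu\to0$, the regions they enclose decrease to a proper compact subset of $S_1$. The level set flow of such a set is empty at all positive times \cite[Section 8.1]{ES}. By continuous dependence, the flows for small $\mu$ have vanished by time $t_0$.

Hence the path contains a surface $M$ that closes and is a limit of surfaces of the path that do not. Let $T\in(0,\infty)$ be the first time at which $M(t)$ meets $Q$.

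\begin{lemma}\label{persist}
At each regular time $t<\min(T,T_{\rm pos})$, the surface $M(t)$ is the union of a $Q$-surface and finitely many spheres.
\end{lemma}

\begin{proof}
The total genus of $M(t)$ is at most $N-1$. By Lemma \ref{quad} it suffices to find a component of $M(t)\cap\Delta$ that meets all three walls.

If every component missed $W_2$ or $W_3$, each component of $M(t)$ would lie in a copy of $U_2$ or $U_3$. These sets are convex and disjoint from $Q$, so the flow would never meet $Q$. Thus some component meets both $W_2$ and $W_3$. If it missed $W_1$, it would generate a closed surface in $U_1\setminus e_1$ containing a loop around $e_1$. That surface is not a sphere, and $M(t)$ contains $N$ disjoint copies of it. This contradicts the bound on the genus.
\end{proof}

Every $p\neq0$ lies in a copy of some $U_i$. By Lemmas \ref{quad} and \ref{persist}, every blow-up at such a point, at a time $t\leq\min(T,T_{\rm pos})$, has genus zero. Since $0\notin M(t)$ for $t<T$, Theorem \ref{flow}(3) gives $T\leq T_{\rm pos}$. Choose $p\in M(T)\cap Q$, and let $\Sigma$ be a blow-up at $(p,T)$.

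Suppose that $p\neq0$, and let $L$ be the line spanned by $p$. Then $\Sigma$ is a plane, sphere or cylinder, invariant under the stabilizer of $p$. It cannot cross $L$ transversally, because the surfaces $M(t_j)$ miss $Q$. An invariant plane containing $L$ is a mirror plane. If $\Sigma$ were such a plane, the single-sheeted symmetric graphs converging to it would lie in it, and so would meet $Q$. Thus $\Sigma$ is the cylinder about $L$.

For large $j$, the function $w(\cdot,t_j)$ is positive on $Q$, and hence negative on the outer side of the nearly cylindrical neck. A large dilate of Angenent's torus encircles the cylinder without meeting it. So $\{w(\cdot,t_j)<0\}$ contains such a torus centered at $p$. Then all surfaces of the path near $M$ close, contrary to the choice of $M$.

Therefore $p=0$, and $\Sigma$ is $G$-invariant. Since $\Sigma$ is connected and has multiplicity one, it is the limit of the rescaled $G$-invariant components of the $M(t_j)$. By Lemma \ref{persist}, $\Sigma$ is a $Q$-shrinker. Finally $F(\Sigma)\leq F(M/\sqrt T)\leq F_0$ by \eqref{scales}. By Theorem \ref{compact}, $\Sigma$ is closed, and so it has genus $N-1$. Taking $N=6,8,12,20,30$ completes the proof.\qed

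\subsection{Further discussion}
It remains open whether there is a closed self-shrinker of genus $3$ with tetrahedral symmetry. Our argument fails there at two points. First, the cones $U_i$ about the axes of order three are too wide for Lemma \ref{finger}. Second, there may be only four ends, and then the bound \eqref{tube} is only about $0.6$ times its octahedral value.

Some quantitative input seems necessary. If $Q$ is replaced by many equally spaced rays in a plane, the flow argument still produces a self-shrinker, but that surface is known to be non-compact \cite{HMW}.

\end{document}
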